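# Characters of all irreducible representations of reductive p-adic groups are motivic near the identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cluckers, Cunningham, Gordon and Spice proved that certain toral supercuspidal characters of symplectic and orthogonal groups, of a fixed depth and divided by the formal degree, are quotients of motivic functions near the identity. We prove that, in large residue characteristic, one motivic function gives the characters of all irreducible representations, of all depths, of all reductive groups of bounded dimension. The neighbourhood on which this holds is of optimal order in the depth. On the whole topologically unipotent set, each character is the transform of a torus character by a motivic kernel. It follows that the coefficients of the local character expansion are motivic.

## 1. Introduction

Let $F$ be a non-archimedean local field of any characteristic, with a uniformizer and with residue field $\mathbb F_q$ of characteristic $p$. Let $\psi$ be an additive character of $F$ inducing a nontrivial character $\bar\psi$ of $\mathbb F_q$. We use the same letter for an $F$-group and its $F$-points. For $G$ reductive, $G_t$ is the union of the Moy–Prasad groups $G_{x,t}$. For large $p$, $G_{0+}$ is the set of topologically unipotent elements. We write $\Theta_\pi$ for the character of $\pi$ as a function on the regular semisimple set.

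"Definable" refers to the Denef–Pas language. For a definable set $X$, let $\mathcal C(X)$ be the $\mathbb Q$-algebra generated by

- the functions $\alpha$ and $q^\alpha$, for definable $\alpha:X\to\mathbb Z$;
- the constants $(1-q^{-i})^{-1}$;
- the functions $x\mapsto\#Y_x$, for definable $Y\subset X\times\mathbb F_q^k$.

Adjoining the sums $\sum_{y\in Y_x}\psi(g(x,y))\bar\psi(g'(x,y))$, with $g,g'$ definable, gives the algebra $\mathcal C^{\exp}(X)$ of [CL]. A *motivic function* is an element of $\mathcal C^{\exp}(X)\otimes\bar{\mathbb Q}$. It is a single expression that specializes to every $(F,\psi)$ with $p$ large.

### Previous results

The main theorem of [CCGS] concerns symplectic and split special orthogonal groups, a fixed depth $r>0$, and "restricted" toral supercuspidal representations. It expresses $\Theta_\pi/\deg\pi$ on $G_r$ as a quotient of two motivic functions. Gordon [Go] had treated depth-zero Deligne–Lusztig supercuspidals of symplectic and odd orthogonal groups.

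Cluckers, Gordon and Halupczok [CGH1, CGH3] later proved that Fourier transforms of orbital integrals are motivic for all reductive groups. This covers characters given near the identity by a single such transform, such as those of regular supercuspidal representations [AS, DR, FKS]. Spice [Sp] reduced tame supercuspidal characters to those of depth zero.

For general representations, the motivic nature of the characters, and of the coefficients in their local expansions, is described in [CGH2] as "far from known". I know of no later solution.

### New results

**Theorem 1.** *For every $n$ and every $\varepsilon>0$ there are an integer $p_0$ and a motivic function $\Phi(b,\gamma)$ with the following property. Let $p>p_0$, let $G$ be a connected reductive $F$-group of dimension at most $n$, and let $\pi$ be any irreducible smooth complex representation of $G$, of any depth $r$. Then for every code $b$ of $\pi$,*
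$$\Theta_\pi(\gamma)=\Phi(b,\gamma)\qquad\text{for all regular semisimple }\gamma\in G_{\varepsilon r}\cap G_{0+}.$$

Every $\pi$ contains a *datum* (§2). This is a sequence of twisted Levi subgroups $G^j$ with generic characters $\phi_j$ of depths $r_j$. We call $(\vec G,\vec r)$ its *shape*. A *code* of $\pi$ (§7) consists of coordinates for such a datum, coordinates for auxiliary choices depending only on the shape, and one element of a finite set that depends only on $n$.

The quantity $\varepsilon r$ cannot be replaced by any $f(r)=o(r)$. For $F=\mathbb F_p((t))$, all values of $\Phi$ lie in one number field. But $1+t^k$ has order greater than $r/k$ modulo $t^{r+1}$. So the depth-$r$ characters of $GL_1$ take values of unbounded order on $G_{f(r)}\cap G_{0+}$.

On all of $G_{0+}$ one must therefore admit multiplicative characters, and nothing else is needed. Let $Z^j$ be the connected centre of $G^j$. Put
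$$A=\prod_j Z^j_{0+}/Z^j_{r_j+},\qquad \phi(a)=\prod_j\phi_j(a_j).$$

**Theorem 2.** *For every $n$ there are integers $p_0$ and $C$, a finite set $\mathcal R\subset\bar{\mathbb Q}(t)$, and a function $\mathcal K(b,a,\gamma)$ of class $\mathcal C$ with the following property. Let $p>p_0$ and $\dim G\le n$. To each shape one can attach at most $C$ parameters $b_\nu$ such that, for every irreducible $\pi$ containing a datum $\vec\phi$ of that shape, there are $R_\nu\in\mathcal R$ with*
$$\Theta_\pi(\gamma)=\sum_\nu R_\nu(\sqrt q)\sum_{a\in A}\phi(a)\,\mathcal K(b_\nu,a,\gamma)\qquad\text{for all regular semisimple }\gamma\in G_{0+}.$$

In particular, the irreducible representations containing a given datum have only boundedly many distinct characters on $G_{0+}$. The bound is independent of the field and of the depth.

**Corollary 3.** *For $\dim G\le n$ and $p$ large in terms of $n$, the coefficients $c_{\mathcal O}(\pi)$ of the local character expansion are given, for all irreducible $\pi$, by fixed motivic functions of a code of $\pi$ and a list of representatives of the nilpotent orbits.*

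Compared with [CCGS], Theorem 1 removes the restrictions on the group and on the representation. It is uniform in the depth, holds on a larger set, and involves no formal degree or other denominator.

The bound $p_0$ is not explicit. The parameters have valued-field and integer coordinates, whereas those of [CCGS], for a fixed depth, lie in the residue field. I do not claim that codes are unique, or that the set of codes is definable.

The proof writes $\Theta_\pi$ as a sum of boundedly many integrals (§5) and shows that their coefficients come from a finite list (§6). The resolution behind §5 follows the method of Schneider–Stuhler [SS] and Meyer–Solleveld [MS]. Versions built from types are due to Broussous–Schneider [BS] for $GL_N$ and to Dat–Fintzen [DF] for tame groups. I claim no novelty for §§3–4, but prove the statements in the form needed here.

## 2. Buildings and types

Fix $n$. "Bounded" means bounded in terms of $n$. We assume that $p$ exceeds a bound depending only on $n$, which we increase finitely many times.

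### Coordinates

Tori of dimension at most $n$ have splitting fields of bounded degree. Let $E$ be the compositum of these fields. The tame Galois group has two generators, so $E/F$ is Galois of bounded degree, prime to $p$. Put $m=2[E:F]^2$.

There are finitely many possibilities for the root datum of $G$ with its Galois action. Identify $G_E$ with $\mathbf G_E$, where $\mathbf G\subset GL_N$ belongs to a fixed finite list of split reductive group schemes over $\mathbb Z$, with diagonal maximal torus $\mathbf T$. Thus $G$ and $\mathfrak g$ lie in $\mathfrak{gl}=M_N(E)$.

The enlarged building $\mathcal B$ of $G$ is the Galois-fixed part of that of $G_E$. We have $G_{x,t}=G\cap(1+\mathfrak{gl}_{x,t})$ for $t>0$. The Moy–Prasad isomorphism
$$G_{x,(t/2)+}/G_{x,t+}\cong\mathfrak g_{x,(t/2)+}/\mathfrak g_{x,t+}$$
*matches* $h$ with $Y$ when $h-1-Y\in\mathfrak{gl}_{x,t+}$.

Fix an invariant form on $\mathfrak g$ such that the annihilator of $\mathfrak g_{x,t}$ under $\psi\langle\,,\rangle$ is $\mathfrak g_{x,(-t)+}$ [AR, Prop. 4.1]. Buildings of twisted Levi subgroups are regarded as convex subsets of $\mathcal B$.

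### Cells

The *coordinates* on an apartment of $\mathcal B$ are the restrictions of the affine roots of $G_E$, together with the central coordinates given by a basis of $X_F^*(G)$. The basis is fixed once for each root datum with Galois action. The hyperplanes on which a nonconstant coordinate lies in $\frac1m\mathbb Z$ cut $\mathcal B$ into bounded, relatively open polytopes, called *cells*. This decomposition is $G$-invariant. Write $x\le z$ if $x$ lies in the closure of the cell of $z$.

**Lemma 2.1.** *There is a point $o\in\mathcal B$ all of whose coordinates lie in $\frac1m\mathbb Z$. For a twisted Levi subgroup $H$, the building $\mathcal B(H)$ is a subcomplex with boundedly many $H$-orbits of cells.*

*Proof.* Let $S'$ be a maximal split torus of $H$, and let $T\supset S'$ be a maximal torus of $H$. The apartment $\mathcal A'$ of $S'$ is the Galois-fixed part of the apartment of $T_E$. Average the Galois orbit of a special vertex with zero central component. This gives $y\in\mathcal A'$ with all coordinates in $\frac1m\mathbb Z$, proving the first assertion.

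The torus $S'$ is the split centre of the Levi subgroup $Z_G(S')$. So, inside the apartment of a maximal split torus $S\supset S'$ of $G$, the set $\mathcal A'$ is cut out by equations $\alpha=\alpha(y)$ with $\alpha$ affine roots. It is therefore a subcomplex. The $X_*(S')$-orbits of its cells inject into the $X_*(S)$-orbits of cells of the larger apartment. The latter are boundedly many, since only finitely many arrangements occur. ∎

### Data

A *shape* consists of twisted Levi subgroups $H=G^0\subseteq\dots\subseteq G^d=G$, with $0\le d\le n+1$, and numbers $0<r_0<\dots<r_{d-1}$ in $\operatorname{ord}(E^\times)$. Put $s_j=r_j/2$.

A *datum* adds characters $\phi_j$ of $G^j$ of depth $r_j$, for $j<d$, that are generic. This means that $\phi_j$ is given on each $G^j_{x,r_j}/G^j_{x,r_j+}$ by $\psi\langle X_j,\cdot\rangle$, where $X_j$ is central in $\mathfrak g^j$ of depth $-r_j$, and $\operatorname{ord}d\alpha(X_j)=-r_j$ for all roots $\alpha$ of $G^{j+1}$ not in $G^j$.

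Repeated groups are allowed for convenience. Merging them, and twisting away a character of $G$, recovers the conventions of [Yu, KY].

For $x\in\mathcal B(H)$, with stabilizer $H_x$, put
$$J_x=\prod_j G^{j+1}_{x,s_j},\qquad K_x=H_xJ_x,\qquad K^1_x=H_{x,0+}J_x,\qquad K_x^+=H_{x,0+}\prod_jG^{j+1}_{x,s_j+}.$$
Let $\mathsf H_x$ be the reductive quotient at $x$. The group $\bar H_x=H_x/H_{x,0+}=K_x/K^1_x$ contains $\mathsf H_x(\mathbb F_q)$ with bounded index.

Let $\mathfrak n^j=(\mathfrak g^j)^\perp$. Let $W^j_x\subset G_{x,s_j+}$ consist of the elements matching elements of $\mathfrak n^j_{x,s_j+}$ modulo depth $r_j+$. We have $G^j_{x,0+}=Z^j_{0+}\times(G^j_{\rm der})_{x,0+}$, and $\phi_j$ kills the second factor [Ka, §3.5]. Let
$$\delta_{j,x}:G^j_{x,0+}G_{x,s_j+}\to Z^j_{0+}/Z^j_{r_j+}$$
be the homomorphism that is the projection on $Z^j_{0+}$ and kills $(G^j_{\rm der})_{x,0+}W^j_x$. Together these give $\delta_x:K_x^+\to A$. Then $\theta_x=\phi\circ\delta_x$ is the character of [Yu, §4]. Let $\Pi_x$ be the corresponding idempotent in the Hecke algebra $\mathcal H(G)$.

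The pair $(K_x^+,\delta_x)$ is $H$-equivariant and depends only on the cell of $x$. If $x\le z$, then $K_x^+\subset K_z^+$, the map $\delta_z$ extends $\delta_x$, and $J_z\subset J_x$.

We use three published facts.

**(T1)** [Yu, §§4, 11; KY, §7]. The group $K_x^+$ is normal in $K_x$. There is a representation $\kappa_x$ of $K_x$, of dimension $[K^1_x:K_x^+]^{1/2}$, that is irreducible on $K^1_x$ and on which $K_x^+$ acts by $\theta_x$.

Consequently $\kappa_x|_{K_x^1}$ is the only irreducible representation of $K^1_x$ containing $\theta_x$, and its character vanishes off $K_x^+$. For a smooth representation $V$ we get
$$\Pi_xV=\kappa_x\otimes\rho_x,\qquad\rho_x=\operatorname{Hom}_{K^1_x}(\kappa_x,V),$$
where $\rho_x$ is a representation of $\bar H_x$.

**(T2)** [Fi, Thm. 7.12]. Every irreducible $(\pi,V)$ *contains* some datum, meaning that $\Pi_xV\ne0$ for some $x$. Its depth is then $r_{d-1}$, or $0$ if $d=0$.

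**(T3)** [KY, §§4–6]. Let $M^0$ be a Levi subgroup of $H$ with split centre $S$. Put $M^j=Z_{G^j}(S)$ and $M=M^d$. The restrictions $\phi_j|_{M^j}$ form a datum for $M$. Let $MU$ and $M\bar U$ be opposite parabolic subgroups, and let $x\in\mathcal B(M^0)$. Then
$$K_x^+=(K_x^+\cap\bar U)(K_x^+\cap M)(K_x^+\cap U).$$
Call $x$ *generic* if no affine root with gradient nontrivial on $S$ takes a value in $\frac1m\mathbb Z$ at $x$. For generic $x$, the character $\theta_x$ kills the outer two factors, and the Jacquet map $V\to V_U$ is injective on $\Pi_xV$.

By restriction from a nearby generic point, $\theta_x$ kills the outer factors for every $x\in\mathcal B(M^0)$.

## 3. Three lemmas on types

The first lemma is Yu's intertwining argument [Yu, §§8–9], carried out for two points.

**Lemma 3.1.** *If $x,y\in\mathcal B(H)$ and $\Pi_x\,g\,\Pi_y\neq0$, then $g\in J_xHJ_y$.*

*Proof.* The hypothesis says that $\theta_x$ and ${}^g\theta_y$ agree where both are defined. We induct on $d$, the case $d=0$ being trivial. Write $G',r,s,X,\mathfrak n$ for $G^{d-1},r_{d-1},s_{d-1},X_{d-1},\mathfrak n^{d-1}$.

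Put $\mathfrak i_x=\mathfrak g'_{x,r}\oplus\mathfrak n_{x,s+}$. If $h$ matches $Y\in\mathfrak i_x$ modulo depth $r+$, then $\theta_x(h)=\psi\langle X,Y\rangle$.

Let $Y\in\mathfrak i_x\cap{}^g\mathfrak i_y$. Root coordinates for an apartment containing $x$ and $gy$ give an element of $G(E)$ matching $Y$ at both points. Such elements form a Galois-stable coset of a pro-$p$ group. Since $p\nmid[E:F]$, one of them lies in $G$. Hence $\psi\langle X-{}^gX,Y\rangle=1$. By duality, $X+\mathfrak i_x^\perp$ meets ${}^g(X+\mathfrak i_y^\perp)$, where $\mathfrak i_x^\perp=\mathfrak g'_{x,(-r)+}\oplus\mathfrak n_{x,-s}$.

The map $\operatorname{ad}X:\mathfrak n_{x,t}\to\mathfrak n_{x,t-r}$ is bijective. So if an element of $X+\mathfrak i_x^\perp$ has $\mathfrak n$-component of depth $t-r$, with $t\ge s$, then conjugation by a suitable element of $G_{x,t}$ increases that depth. In the limit, every element of $X+\mathfrak i_x^\perp$ is $G_{x,s}$-conjugate into $X+\mathfrak g'_{x,(-r)+}$.

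The groups $G_{x,s}$ and $G_{y,s}$ normalize $\theta_x$ and $\theta_y$ respectively. After multiplying $g$ by their elements, we may assume
$$X+Y_1={}^g(X+Y_2),\qquad Y_1\in\mathfrak g'_{x,(-r)+},\quad Y_2\in\mathfrak g'_{y,(-r)+}.$$

We claim that $g\in G'$. To check this, work over $\bar F$ and take semisimple parts. Multiplying $g$ by elements of $G'$, we may put $Y_1,Y_2$ in the Lie algebra of one maximal torus $T\subset G'$. The connected centralizers of $X+Y_i$ lie in $G'$, so we may also assume that $g$ normalizes $T$. Then $g$ fixes $X$ modulo depth $(-r)+$. By [St], the stabilizer of this reduction in the Weyl group is generated by reflections. By genericity it is the Weyl group of $G'$, which proves the claim.

Now restrict to $G'$, cancel $\phi_{d-1}$, and apply the induction hypothesis. ∎

**Lemma 3.2.** *If $x,y\in\mathcal B(H)$, $z\in[x,y]$ and $x\le z$, then $\Pi_x\Pi_y=\Pi_z\Pi_y$.*

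*Proof.* Apply (T3) with $S$ a maximal split torus of $H$ whose apartment contains $x$ and $y$. Choose $U$ with roots nonnegative on $y-x$. As $w$ moves from $x$ to $y$, the group $K_w^+\cap U$ grows, $K_w^+\cap M$ is constant, and $K_w^+\cap\bar U$ shrinks. Thus $K_z^+=K_x^+(K_z^+\cap U)$ and $K_z^+\cap U\subset K_y^+\cap U$. If $e$ denotes averaging over $K_z^+\cap U$, then $\Pi_z=\Pi_xe$ and $e\Pi_y=\Pi_y$. ∎

Let $x\le z$ in $\mathcal B(H)$. Then $H_{z,0}/H_{x,0+}$ is a parabolic subgroup $\mathsf P$ of $\mathsf H_x(\mathbb F_q)$, with unipotent radical $\mathsf U=H_{z,0+}/H_{x,0+}$.

**Lemma 3.3.** *(a) Extend $\theta_z$ by zero. For $h\in H_{z,0+}J_x$,*
$$\operatorname{tr}\kappa_x(h)=\frac{\dim\kappa_x}{\operatorname{vol}K^1_x}\int_{K^1_x}\theta_z(khk^{-1})\,dk .$$
*(b) For any smooth representation of $H_{x,0}J_x$, the representations $\rho_z$ and $\rho_x^{\mathsf U}$ of $\mathsf H_z(\mathbb F_q)$ differ by a character twist.*

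*Proof.* Let $\tilde\kappa$ be induced from $\kappa_z$ on $H_{z,0}J_z$ to $H_{z,0}J_x$. The quotient $\mathsf V=K^1_x/K_x^+$ is the sum over $j$ of the depth-$s_j$ graded pieces of $\mathfrak g^{j+1}/\mathfrak g^j$ at $x$. Write $\mathsf V=\mathsf V_-\oplus\mathsf V_0\oplus\mathsf V_+$ according to the sign of the weight on $z-x$. The nondegenerate forms $\langle X_j,[\,,]\rangle$ show that $|\mathsf V_-|=|\mathsf V_+|$.

The index of the induction is $|\mathsf V_-|$, and $\dim\kappa_z=|\mathsf V_0|^{1/2}$. So $\dim\tilde\kappa=\dim\kappa_x$. Since $K_x^+$ acts on $\tilde\kappa$ by $\theta_x$, both representations restrict to the same irreducible representation of $K^1_x$. They therefore differ by a character of $\mathsf P$. For large $q$ this character kills $\mathsf U$, because $\mathsf U\subset[\mathsf P,\mathsf P]$.

Frobenius reciprocity now gives (b). Moreover, the restriction of $\kappa_x$ to $H_{z,0+}J_x=K_z^+K_x^1$ is induced from $\kappa_z|_{K_z^1}$, whose character is $(\dim\kappa_z)\theta_z$. The induced character formula gives (a). ∎

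## 4. A resolution

For $y\in\mathcal B$, let $\mathcal X_y$ be the set of idempotents ${}^g\Pi_x$ with $x\in\mathcal B(H)$ and $gx=y$. It depends only on the cell of $y$. It is finite, since its elements come from characters of subgroups of a fixed finite quotient of $G_{y,0+}$.

Suppose that $gx'=x$ and $\Pi_x\cdot{}^g\Pi_{x'}\ne0$. Lemma 3.1 gives $g=jhj'$ with $j\in J_x$, $h\in H$, $j'\in J_{x'}$. Then $hx'=x$, so ${}^g\Pi_{x'}=\Pi_x$. This has three consequences.

- Distinct elements of $\mathcal X_y$ are orthogonal, so their sum $e_y$ is an idempotent.
- The stabilizer of the pair $(x,\Pi_x)$ in $G$ is $K_x$.
- The $G$-orbits of pairs $(y,\Pi)$, with $\Pi\in\mathcal X_y$, correspond to the $H$-orbits on $\mathcal B(H)$.

For cells $\sigma,\tau$, let $\sigma\tau$ be the cell first entered by a geodesic from a point of $\sigma$ to a point of $\tau$. In an apartment this is the usual product of faces of a hyperplane arrangement. Thus $\sigma\le\sigma\tau$. If $\tau'\le\tau$, then $\tau'\tau=\tau$ and $(\sigma\tau')\tau=\sigma\tau$.

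**Lemma 4.1.** $e_\sigma e_\tau=e_{\sigma\tau}e_\tau$.

*Proof.* Take $y\in\sigma$, $y'\in\tau$ and $z\in[y,y']\cap\sigma\tau$. Since $\mathcal B(H)$ is a subcomplex, every element of $\mathcal X_z$ is dominated by an element of $\mathcal X_y$. Hence $e_ze_y=e_z$.

Let $\Pi\in\mathcal X_y$ and $\Pi'\in\mathcal X_{y'}$ satisfy $\Pi\Pi'\ne0$. By Lemma 3.1, after a simultaneous conjugation we have $y,y'\in\mathcal B(H)$, $\Pi=\Pi_y$ and $\Pi'=\Pi_{y'}$. Lemma 3.2 then gives $e_z\Pi\Pi'=\Pi\Pi'$. Summing, $e_ye_{y'}=e_ze_ye_{y'}=e_ze_{y'}$. ∎

In particular $e_\tau V\subset e_{\tau'}V$ when $\tau'\le\tau$. For a subcomplex $\Sigma$ we thus obtain a subcomplex
$$C_\bullet=\bigoplus_{\tau\subset\Sigma}[\tau]\otimes e_\tau V$$
of the oriented chains of $\Sigma$ with coefficients in $V$.

**Proposition 4.2.** *If $\Sigma$ is finite and convex, then $C_\bullet$ is a resolution of $V_\Sigma=\sum_{\tau\subset\Sigma}e_\tau V$.*

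*Proof.* Let $D=\bigoplus_{\omega\subset\Sigma}C_\bullet(\bar\omega;\mathbb Z)$, and write $(\omega,c)$ for a chain $c$ in the summand $\omega$. By convexity, each cell $\tau$ of $\Sigma$ acts on $D$ by the idempotent chain map $(\omega,c)\tau=(\omega\tau,c)$. Its image $D\tau$ is a direct sum of chain complexes of closed cells.

Choose a vertex $v_\sigma$ of each cell $\sigma$, and put $\beta=\sum_\sigma(-1)^{\dim\sigma}(\sigma,[v_\sigma])$. Set $\beta_\tau=\beta\tau$ if $\tau$ is a vertex, and $\beta_\tau=0$ otherwise. By induction on $\dim\tau$ we construct $\xi_\tau\in D\tau$ with
$$\partial\xi_\tau=(\tau,[\tau])-\beta_\tau-\sum_{\tau'}[\tau:\tau']\,\xi_{\tau'}\tau. \tag{1}$$

Let $\tau$ be a vertex. The equality $\sigma\tau=\omega$ means that $\sigma\le\omega$ and that, in an apartment containing $\omega$ and $\tau$, the point $\tau$ lies in the relatively open tangent cone of $\omega$ at $\sigma$. The Brianchon–Gram identity says that the alternating sum of the indicator functions of these cones is the indicator function of $\omega$. (This open form follows from the usual closed form by moving the point slightly away from the barycentre of $\omega$.) Hence
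$$\sum_{\sigma:\ \sigma\tau=\omega}(-1)^{\dim\sigma}=\begin{cases}1&\omega=\tau,\\0&\omega\neq\tau.\end{cases}$$
So the right side of (1) has augmentation zero in each summand, and is a boundary.

If $\dim\tau>0$, the induction hypothesis shows that the boundary of the right side of (1) is
$$\sum_{\tau'}[\tau:\tau']\,\beta_{\tau'}\tau+\sum_{\tau',\tau''}[\tau:\tau'][\tau':\tau'']\,\xi_{\tau''}\tau=0.$$
Closed cells are acyclic, so $\xi_\tau$ exists.

For $v\in V$, define a chain map $\operatorname{ev}_v:D\to C_\bullet$ by $(\omega,c)\mapsto c\otimes e_\omega v$. By Lemma 4.1, $\operatorname{ev}_v(\xi\tau)=\operatorname{ev}_v(\xi)$ whenever $v\in e_\tau V$. So (1) shows that $[\tau]\otimes v\mapsto\operatorname{ev}_v(\xi_\tau)$ is a homotopy from the identity of $C_\bullet$ to the composite $C_\bullet\to V_\Sigma\to C_0$, where the last map is $v\mapsto\operatorname{ev}_v(\beta)$. Exactness follows. ∎

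## 5. A character formula

Fix a shape. Let $x$ run through the barycentres of a set of representatives for the $H$-orbits of cells of $\mathcal B(H)$. Write $\dim x$ for the dimension of the cell.

The elements of $p$-power order in $\bar H_x$ are the unipotent elements of $\mathsf H_x(\mathbb F_q)$. For each of their boundedly many $\bar H_x$-classes, choose a representative $u\in H_x$. Choose also a barycentre $z\ge x$ in $\mathcal B(H)$ with $u\in H_{z,0+}$. This is possible because the image of $u$ lies in a rational Borel subgroup.

We obtain boundedly many triples $\nu=(x,z,u)$. For $\pi$ containing a datum of this shape, put
$$c_\nu(\pi)=(-1)^{\dim x}\,\frac{\dim\kappa_x\cdot\operatorname{tr}\rho_x(u)}{|Z_{\bar H_x}(u)|}.$$

Let $\operatorname{dist}(y,y')$ be the largest absolute difference of a coordinate at $y$ and $y'$, computed in a common apartment. The root coordinates differ by at most $k$ exactly when
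$$\mathfrak g(E)_{y,t+k}\subset\mathfrak g(E)_{y',t}\quad\text{for all }t. \tag{2}$$
This condition is convex in $y'$. So the closed balls of integer radius about points of the orbit $Go$ are finite convex subcomplexes.

An element $\gamma\in G_{0+}$ fixes a chamber pointwise, hence fixes a point of $Go$. Let $O(\gamma)$ be the finite set of $\gamma$-fixed points of $Go$ at minimal distance from $o$. Let $\Sigma_k(\gamma)$ be the intersection of the balls of radius $k$ about these points. Define
$$\mathcal K_{l,k}(\nu,a,\gamma)=\frac{\operatorname{vol}\{(g,h)\in G\times(uK_x^1\cap K_z^+):\ gx\in\Sigma_k(\gamma),\ ghg^{-1}\in\gamma G_{o,l},\ \delta_z(h)=a\}}{\operatorname{vol}(K^1_x)\operatorname{vol}(G_{o,l})}.$$
The set in the numerator is compact. The quotient is independent of the Haar measure, of $\vec\phi$, and of $\pi$.

**Proposition 5.1.** *Let $\gamma\in G_{0+}$ be regular semisimple. For all large $l$, and all $k$ large in terms of $l$,*
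$$\Theta_\pi(\gamma)=\sum_\nu c_\nu(\pi)\sum_{a\in A}\phi(a)\,\mathcal K_{l,k}(\nu,a,\gamma).$$

*Proof.* Let $f=1_{\gamma G_{o,l}}/\operatorname{vol}G_{o,l}$. For large $l$ we have $\Theta_\pi(\gamma)=\operatorname{tr}\pi(f)$, and the support of $f$ lies in $G_{0+}$ and fixes $O(\gamma)$ pointwise.

By irreducibility, the finite-dimensional spaces $V_{\Sigma_k(\gamma)}$ exhaust $V$. Take $k$ so large that $\pi(f)V\subset V_\Sigma$, where $\Sigma=\Sigma_k(\gamma)$. Then
$$\operatorname{tr}\pi(f)=\int f(h)\operatorname{tr}(h\mid V_\Sigma)\,dh.$$

Compute the inner trace on the resolution of Proposition 4.2. The element $h$ permutes the summands $[\tau]\otimes\Pi V$, for $\Pi\in\mathcal X_\tau$, and only stable summands contribute. It preserves the orientation of a stable cell, since it lies in a pro-$p$ group and $p$ is odd. Grouping the summands into $G$-orbits gives
$$\Theta_\pi(\gamma)=\sum_x\frac{(-1)^{\dim x}}{\operatorname{vol}K_x}\int_{\{g:\,gx\in\Sigma\}}\int_{K_x}f(ghg^{-1})\operatorname{tr}\kappa_x(h)\operatorname{tr}\rho_x(h)\,dh\,dg .$$

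Only those $h$ whose image in $\bar H_x$ has $p$-power order contribute. The domain of $g$ is right $K_x$-invariant, so the $|\bar H_x|/|Z_{\bar H_x}(u)|$ cosets conjugate to $uK_x^1$ contribute equally. On $uK^1_x$, substitute Lemma 3.3(a) and absorb the conjugating variable into $g$. Finally use $\theta_z=\phi\circ\delta_z$. ∎

## 6. The coefficients come from a finite list

**Proposition 6.1.** *For irreducible $\pi$, the length of $\rho_x$ as a representation of $\mathsf H_x(\mathbb F_q)$ is bounded.*

*Proof.* For each irreducible constituent $\tau$ of $\rho_x$, there is a standard parabolic subgroup such that $\tau^{\mathsf U}$ has a cuspidal constituent. There are boundedly many standard parabolics, and character twists preserve cuspidality. By Lemma 3.3(b), it suffices to bound the length of the cuspidal part of $\rho_z$. Here $z\ge x$ is any one point in the facet of $\mathcal B(H)$ corresponding to the parabolic.

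That facet is open in $z+X_*(S)_{\mathbb R}$, where $S$ is the split centre of a Levi subgroup $M^0$ of $H$, and $z$ is a vertex of the reduced building of $M^0$ [MP, §6]. Choose $z$ generic in the sense of (T3). Then $G^j_{z,t}=M^j_{z,t}G^j_{z,t+}$ for $0\le t\in\frac1m\mathbb Z$. So $\mathsf H_z=\mathsf M^0_z$, and the restriction of $\kappa_z$ satisfies (T1) for $M$.

By (T3), $\rho_z$ embeds in the corresponding representation for the Jacquet module $\pi_U$. This module has bounded length [BZ, §2], and $V\mapsto\rho_z$ is exact. We may therefore assume $G=M$. Thus $S$ is central in $G$, and $z$ is a vertex of the reduced building of $H$.

Let $H_{[z]}$ be the stabilizer of this vertex, and put $\tilde K=H_{[z]}J_z$. Let $e\in\mathcal H(H_{z,0}J_z)$ be the central idempotent selecting the representations $\kappa_z\otimes\tau$ with $\tau$ cuspidal. Since $\kappa_z$ is unique up to a character twist, $\tilde K$ normalizes $e$.

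Let $h\in H\setminus H_{[z]}$. A point $z'\in(z,hz]$ near $z$ determines a proper parabolic subgroup of $\mathsf H_z$. So $e\Pi_{z'}=0$ by Lemma 3.3(b). By Lemma 3.2,
$$ehe=e\Pi_z\Pi_{hz}he=e\Pi_{z'}\Pi_{hz}he=0.$$
With Lemma 3.1, this shows that $e\mathcal H(G)e$ is supported on $\tilde K$. The space $eV$ is zero or a simple module over this algebra. It is therefore zero or irreducible under $\tilde K$.

Since $S$ acts by scalars, the length of $eV$ under $H_{z,0}J_z$ is at most $[H_{[z]}:SH_{z,0}]$. The Kottwitz homomorphism bounds this index by the order of the finite cokernel of $X_*(S)\to\pi_1(H)_I^{\rm Fr}$. Only finitely many such cokernels occur. ∎

The next proposition is deduced from Lusztig's theory. It does not require a connected centre, or knowledge of the scalars relating characters to character sheaves.

**Proposition 6.2.** *There is a finite set $\mathcal P\subset\bar{\mathbb Q}[t]$ with the following property. Let $\mathsf G$ be connected reductive over $\mathbb F_q$, of dimension at most $n$. Then every value of an irreducible character $\chi$ of $\mathsf G(\mathbb F_q)$ at a unipotent element equals $P(\sqrt q)$ for some $P\in\mathcal P$.*

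*Proof.* Consider Frobenius-stable pairs $\iota$ consisting of a unipotent class $\mathsf C$ and an irreducible equivariant local system on it. Let $\mathsf A$ be the component group of the centralizer of a rational point of $\mathsf C$. Normalize the characteristic function $Y_\iota$ so that its values on $\mathsf C$ are values of an irreducible character of $\mathsf A\rtimes\langle{\rm Fr}\rangle$, with ${\rm Fr}$ taken in $\operatorname{Aut}\mathsf A$.

The $Y_\iota$ are linearly independent and boundedly many. Their values lie in a fixed finite subset of $\mathbb Z[\mu_w]$, for a fixed $w$ divisible by $4$.

Let $\iota$ be a cuspidal pair of a twisted Levi subgroup $\mathsf L$. Put
$$z_{\mathsf L}=|Z(\mathsf L)^\circ(\mathbb F_q)|,\qquad f=q^{(\dim\mathsf L-\dim\mathsf C-\dim Z(\mathsf L))/2}\,Y_\iota,\qquad Q=R_{\mathsf L}^{\mathsf G}f,$$
where $R_{\mathsf L}^{\mathsf G}$ is Lusztig induction. For large $p$, the functions $Q$ are the generalized Green functions [Lu2, Thm. 1.14]. The following facts hold; see also [DLM1, §§2–3].

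- **(G1)** [Lu1, §§9, 24]. As $(\mathsf L,\iota)$ runs through its conjugacy classes, the $Q$ form an orthogonal basis of the unipotently supported class functions. Also $z_{\mathsf L}\langle Q,Q\rangle$ is a bounded positive integer, and $z_{\mathsf L}\langle f,f\rangle=1$.
- **(G2)** [Lu1, §24]. We have $Q=\sum_{\iota'}\zeta_{\iota'}P_{\iota'}(\sqrt q)Y_{\iota'}$. The $\zeta_{\iota'}$ are roots of unity. The $P_{\iota'}\in\mathbb Q[t]$ are computed from the root datum and its Frobenius action, so they lie in a fixed finite set.
- **(G3)** [Lu3, §7; DLM2, §2]. The function $|\mathsf A|z_{\mathsf L}f$ is a $\mathbb Z[\mu_w]$-combination of Alvis–Curtis duals of generalized Gelfand–Graev characters of $\mathsf L(\mathbb F_q)$.

Lusztig induction has a rational kernel, so $Q$ takes values in $\mathbb Q(\mu_w,\sqrt q)$. By linear independence, this field contains each $\zeta_{\iota'}$ that occurs in a nonzero term of (G2). The field has bounded degree, so these roots of unity have bounded order. The values of $Q$ thus come from a finite list of polynomials in $\sqrt q$.

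By (G1), it remains to show that the number
$$a=z_{\mathsf L}\langle\chi,Q\rangle=z_{\mathsf L}\langle{}^*R_{\mathsf L}^{\mathsf G}\chi,f\rangle$$
lies in a fixed finite set. By (G3), $|\mathsf A|a\in\mathbb Z[\mu_w]$. So it suffices to bound all Galois conjugates of $a$.

The Mackey formula [BM] writes ${}^*R_{\mathsf L}^{\mathsf G}R_{\mathsf L}^{\mathsf G}$ as a bounded sum of composites of conjugation, restriction and induction within conjugates of $\mathsf L$. By induction on dimension, $R_{\mathsf L}^{\mathsf G}$ has bounded operator norm. Hence the virtual character ${}^*R_{\mathsf L}^{\mathsf G}\chi$ is a signed sum of boundedly many irreducible characters $\chi'$.

The function $|\chi'|$ is invariant under central translation, and distinct central translates of the unipotent set are disjoint. So the restriction of $\chi'$ to the unipotent set has squared norm at most $1/z_{\mathsf L}$. By Cauchy–Schwarz, $z_{\mathsf L}|\langle\chi',f\rangle|\le1$.

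All these functions have cyclotomic values. Galois conjugation therefore commutes with the inner product. It also preserves irreducibility and the norm of $f$. The same bound thus holds for every conjugate. ∎

**Corollary 6.3.** *There is a finite set $\mathcal R\subset\bar{\mathbb Q}[t^{\pm1},(1-t^{-2i})^{-1}:i\ge1]$ such that every $c_\nu(\pi)$ equals $R(\sqrt q)$ for some $R\in\mathcal R$.*

*Proof.* The two propositions handle $\operatorname{tr}\rho_x(u)$. The dimension of $\kappa_x$ is a bounded power of $\sqrt q$. Finally, $|Z_{\bar H_x}(u)|$ is a bounded integer times the number of $\mathbb F_q$-points of a connected linear group of bounded dimension. That number is one of finitely many products of a power of $q$ and cyclotomic polynomials in $q$. ∎

## 7. Proofs of the main results

We use the integration theorem of [CL], in the form given in [CGH1, CGH3]. Integrate a function of class $\mathcal C$ or $\mathcal C^{\exp}$ over a definable family of manifolds with definable volume forms. Then, for large $p$, a function of the parameters of the same class equals the integral wherever it converges absolutely.

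We also need a standard consequence of quantifier elimination.

**Lemma 7.1.** *Let $f\in\mathcal C(X\times\mathbb Z)$. There are $k_0\ge1$ and finitely many $f_{ij}\in\mathcal C(X)$ such that, for large $p$ and each $x$,*
$$f(x,k_0k)=\sum_{i\ge0,\ j\in\mathbb Z}f_{ij}(x)\,k^iq^{jk}\qquad\text{for all large }k.$$
*The same holds for $\mathcal C^{\exp}$.*

*Proof.* By Pas's quantifier elimination, $k$ enters the formulas defining $f$ only through Presburger conditions. Moreover, for fixed $x$, a definable valued-field function of residue and integer variables takes finitely many values.

Take $k_0$ sufficiently divisible. Along multiples of $k_0$, the sets $Y$ and the functions $g,g'$ occurring in $f$ are then eventually independent of $k$. Their eventual values are definable. Each integer-valued definable function is eventually $\alpha(x)+\beta(x)k$, with $\alpha,\beta$ definable and $\beta$ of finite range. Substitute these expressions into $f$. ∎

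Write $\operatorname{CT}_kf=f_{00}$. The sequences $k^iq^{jk}$ are linearly independent. Hence, for any finite linear combination,
$$\sum_\alpha c_\alpha f(x_\alpha,k)=c\ \text{ for all large }k\quad\Longrightarrow\quad\sum_\alpha c_\alpha\operatorname{CT}_kf(x_\alpha)=c. \tag{3}$$

### Proof of Theorem 2

The parameter $b_\nu$ for a triple $\nu=(x,z,u)$ lists the following.

1. Structure constants of $E$, its Galois automorphisms, and a cocycle defining $G$ as a form of $\mathbf G$. This is the standard definable family of reductive groups of [CGH1, §3].
2. An element of $\mathbf G(E)$ conjugating $\mathbf T$ to a maximal torus of $H$, the root subsystems of the $G^j$, and the integers $mr_j$.
3. The element $u$ and the points $o,x,z$. Each point is written as $hv$, with $h\in\mathbf G(E)$ and $v\in X_*(\mathbf T)\otimes\mathbb Q$. The denominator of $v$ is bounded, since only finitely many arrangements occur.
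4. Bases of the Lie algebras of $G$ and of the $Z^j$, which fix Haar measures.

Finite data are coded by integers, and tuples are padded to a fixed length. The values of our functions at tuples not arising in this way are immaterial.

The lattice $\mathfrak{gl}_{hv,t}$ is the $h$-conjugate of a lattice given by linear inequalities on the valuations of matrix entries. The groups $G^j$, $G^j_{\rm der}$, $Z^j$ and the spaces $\mathfrak n^j$ are the rational points of conjugates of finitely many standard ones. So $K^1_x$, $K_z^+$, $G_{o,l}$ and the relation $\delta_z(h)=a$ are definable, uniformly in all parameters including the depths. Here $a$ is given by a representative in $\prod_jZ^j_{0+}$.

By (2), the distance between $G$-translates of $o$ and $x$ is definable. Hence so is the condition $gx\in\Sigma_k(\gamma)$.

The volumes of $G_{o,l}$ and $K_x^1$ equal those of the lattices $\mathfrak g_{o,l}$ and $\mathfrak h_{x,0+}+\sum_j\mathfrak g^{j+1}_{x,s_j}$. Taking determinants of bases shows that they are powers of $q$ with definable exponents.

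By the integration theorem, $\mathcal K_{l,k}$ is therefore a function of class $\mathcal C$ in $(b_\nu,a,\gamma,l,k)$. Put
$$\mathcal K=\operatorname{CT}_l\operatorname{CT}_k\,\mathcal K_{l,k}.$$
By (3), it depends only on the class of $a$ in $A$. Applying (3) twice to Proposition 5.1, and then Corollary 6.3, gives the theorem. ∎

### Proof of Theorem 1

Fix an integer $L\ge N\max(2,1/\varepsilon)$, and assume $p>L$. Choose a datum in $\pi$ by (T2).

We first show that, for $\gamma\in G_{\varepsilon r}\cap G_{0+}$,
$$\mathcal K(b_\nu,a,\gamma)=0\quad\text{unless }a_j\in Z^j_{r_j/L}\text{ for all }j. \tag{4}$$
There is nothing to prove if $d=0$. Otherwise $G_{\varepsilon r}$ is open and conjugation-invariant. So by (3) it suffices to show that $\delta_{j,z}(h)\in Z^j_{r_j/L}$ for all $h\in K_z^+\cap G_{\varepsilon r}$.

Write $h=h'h''$, with $h'\in G^j_{z,0+}$ and $h''\in W^j_z$. The matrices $h-1$ and $h'-1$ lie in $\mathfrak{gl}_{z,0}$ and agree modulo $\mathfrak{gl}_{z,s_j}$. So their characteristic polynomials agree modulo elements of valuation at least $s_j$. The eigenvalues of $h-1$ have valuation at least $\varepsilon r$. Hence those of $h'-1$ have valuation at least
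$$\min(\varepsilon r,s_j)/N\ \ge\ r_j/L.$$

The weights of a faithful representation generate the character lattice. So $\operatorname{ord}(\chi(h')-1)\ge r_j/L$ for every algebraic character $\chi$ of $G^j_E$. These characters restrict to a subgroup of index prime to $p$ in $X^*(Z^j_E)$. The $Z^j$-component of $h'$ therefore lies in $Z^j_{r_j/L}$, proving (4).

Let $\log_L(1+Y)=\sum_{i=1}^L(-1)^{i-1}Y^i/i$. For $x\in\mathcal B(H)$, this defines a homomorphism $Z^j_{r_j/L}\to\mathfrak{gl}/\mathfrak{gl}_{x,r_j+}$ with kernel $Z^j_{r_j+}$. Indeed, the error terms are $p$-integral and have degree greater than $L$. Characters of a subgroup extend, so there is an $F$-linear form $\lambda_j$ on $\mathfrak{gl}$ with
$$\phi_j=\psi\circ\lambda_j\circ\log_L\quad\text{on }Z^j_{r_j/L}.$$

By (4), the inner sum in Theorem 2 equals
$$\operatorname{vol}\Big(\prod_jZ^j_{r_j+}\Big)^{-1}\int_{\prod_jZ^j_{r_j/L}}\psi\Big(\sum_j\lambda_j(\log_La_j)\Big)\,\mathcal K(b_\nu,a,\gamma)\,da .$$
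The volume is again a definable power of $q$. So this expression is of class $\mathcal C^{\exp}$ in $(b_\nu,\vec\lambda,\gamma)$.

Finally, $\sqrt q=\zeta\sum_{y\in\mathbb F_q}\bar\psi(y^2)$ for a fourth root of unity $\zeta$. So $R(\sqrt q)$ is a motivic function of the finite parameter $(R,\zeta)$.

Define a **code** of $\pi$ to be any tuple
$$b=\big((b_\nu)_\nu,\ (\lambda_j)_j,\ (R_\nu)_\nu,\ \zeta\big)$$
obtained as above, with $R_\nu(\sqrt q)=c_\nu(\pi)$. The right side of Theorem 2 is now one motivic function $\Phi(b,\gamma)$. ∎

### Proof of Corollary 3

For large $p$ there are boundedly many nilpotent orbits $\mathcal O_\alpha\subset\mathfrak g^*$, and their Kirillov–Kostant measures $\mu_\alpha$ are Radon measures. The local character expansion states that
$$\operatorname{tr}\pi(f\circ\mathsf e^{-1})=\sum_\beta c_{\mathcal O_\beta}(\pi)\,\mu_\beta(\hat f)$$
for $f$ supported near $0$, where $\hat f(\xi)=\int f(Y)\psi(-\xi(Y))\,dY$ [HC, De]. Here $\mathsf e$ is the exponential map or, in positive characteristic, the inverse of a quasi-logarithm [BKV, App. C]. The function $\Theta_\pi$ is locally integrable and represents $\operatorname{tr}\pi$ [HC, CGH1].

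We use test functions in the style of [MW]. Give representatives $\xi_\alpha\in\mathcal O_\alpha$ as $F$-linear forms on $\mathfrak{gl}$. Fix $i\ge0$, and let $t\in F^\times$ have valuation $l$, large in terms of $i$, $\pi$ and the $\xi_\alpha$. Put
$$T_\alpha=\frac1{\operatorname{vol}G_{o,2l-i}}\int_{G_{o,2l-i}}\Phi(b,h)\,\psi\big(t^{-2}\xi_\alpha(h-1)\big)\,dh .$$
This is a motivic function.

We have $\mathsf e(Y)\equiv1+Y$ modulo $\mathfrak{gl}_{o,3l}$ for $Y\in\mathfrak g_{o,2l-i}$. So the Fourier transform of the test function is the indicator function of $t^{-2}(\xi_\alpha+\mathfrak g^*_{o,i+})$. By Theorem 1 and the homogeneity of nilpotent orbital integrals,
$$T_\alpha=\sum_\beta \mathsf M_{\alpha\beta}\,q^{l\dim\mathcal O_\beta}\,c_{\mathcal O_\beta}(\pi),\qquad \mathsf M_{\alpha\beta}=\mu_\beta(\xi_\alpha+\mathfrak g^*_{o,i+}).$$

The entries of $\mathsf M$ are of class $\mathcal C$ by the integration theorem. The point $\xi_\alpha$ lies in the closure of no other orbit of equal or smaller dimension. So $\mathsf M$ is triangular for large $i$.

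By the implicit function theorem, for large $i$ the entry $\mathsf M_{\alpha\alpha}$ is the volume of the lattice $\mathfrak g^*_{o,i+}\cap T_{\xi_\alpha}\mathcal O_\alpha$ in the tangent space. This is a definable power of $q$.

Cramer's rule thus expresses each $c_{\mathcal O_\beta}(\pi)$ as a motivic function of $(b,\vec\xi,i,t)$, valid for large $i$ and then large $l$. Average over the $t$ of valuation $l$, apply $\operatorname{CT}_l$ and then $\operatorname{CT}_i$, and use (3). ∎
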